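\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=24mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal E}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Anti-self-dual connections on positive bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let \(P\) be a principal bundle over a closed, oriented four-manifold, with any compact connected structure group \(G\). We prove that \(P\) carries a connection with holonomy \(G\) which is anti-self-dual for some Riemannian metric if and only if its Chern--Weil numbers are positive. In particular, every such manifold has a metric with an irreducible \(SU(2)\)-instanton of charge one, however negative the expected dimension of the moduli space. For tori, the result contains the theorems of Shevchishin and Smirnov on \((-1)\)- and \((-2)\)-spheres, without their restriction on \(b_2^+\). We first solve the equation after attaching many one-handles, and then remove the handles by surgery along loops with trivial holonomy.
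\end{abstract}

\maketitle

\section{Main result}\label{main}
Throughout, \(X\) is a closed, connected, oriented smooth \(4\)-manifold, and \(G\) is a nontrivial compact connected Lie group with a fixed invariant inner product on its Lie algebra \(\fg\). A metric \(g\) on \(X\) splits \(2\)-forms into self-dual (SD) and anti-self-dual (ASD) parts:
\[
\Lambda^2=\Lambda^+\oplus\Lambda^-.
\]
This splitting depends only on the conformal class of \(g\). Let \(P\to X\) be a principal \(G\)-bundle, with adjoint bundle \(\fg_P\). By an \emph{instanton} on \(P\) we mean a pair \((g,A)\), consisting of a smooth metric and a smooth connection, such that \(F_A^+=0\). Thus the metric is one of the unknowns.

Which bundles carry instantons? For a torus, this asks which collections of integral classes can be represented by ASD harmonic forms, and so concerns the image of the period map of \(X\). For any group, there is a necessary condition. If \(b\) is an invariant symmetric bilinear form on \(\fg\), then the \emph{charge}
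\begin{equation}\label{charge}
\kappa_b(P)=-\int_X b(F_A\wedge F_A)=\int_X\bigl(|F_A^-|_b^2-|F_A^+|_b^2\bigr)
\end{equation}
depends neither on \(g\) nor on \(A\). Call \(P\) \emph{positive} if \(\kappa_b(P)>0\) for every nonzero, positive semidefinite, invariant \(b\). For \(SU(n)\) this means \(c_2(P)>0\), and for \(SO(3)\) it means \(p_1(P)<0\). For \(U(1)^n\) it means that the \(n\) Chern classes have a negative-definite intersection matrix.

We show that there is no other obstruction.

\begin{theorem}\label{t:main}
The bundle \(P\) carries an instanton \((g,A)\) with holonomy group \(G\) if and only if \(P\) is positive.
\end{theorem}

An ASD connection with vanishing charges is flat. Hence the theorem answers the question above completely for simple groups.

\begin{corollary}\label{c:simple}
Suppose that \(\fg\) is simple. Then \(P\) has a connection which is ASD for some metric if and only if \(P\) is positive or admits a flat connection.
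\end{corollary}

At the opposite extreme, take \(G=U(1)^n\).

\begin{corollary}\label{c:torus}
If \(e_1,\dots,e_n\in H^2(X;\Z)\) have a negative-definite intersection matrix, then there is a metric for which every \(e_i\) is represented by an ASD harmonic form.
\end{corollary}

For \(n=1\), Corollary~\ref{c:torus} follows from the work of Gay and Kirby \cite{GK}; see also \cite{ADK}. Shevchishin and Smirnov \cite{SS1,SS2} proved it when \(b_2^+\le3\) and the \(e_i\) are dual to disjoint \((-1)\)- or \((-2)\)-spheres. When \(b_2^+=1\), it follows from Scaduto's theorem on the period map \cite{Sc}.

For nonabelian groups, the classical existence theorems fix the metric and require the charge to be large enough. Taubes \cite{T82,T84} constructed \(SU(2)\)-instantons once \(c_2\) exceeds a bound which grows linearly with \(b_2^+\). On an algebraic surface with a Hodge metric, existence of an irreducible solution is equivalent to existence of a stable holomorphic structure \cite{D85}. As observed in \cite{SS2}, the abelian problem differs from Taubes' in having negative index. Theorem~\ref{t:main} covers the whole range of negative index, for every group.

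\begin{remark}
Here are some bundles to which the theorem applies.
\begin{enumerate}
\item The \(SU(2)\)-bundle with \(c_2=1\) over a K3 surface, and the \(SO(3)\)-bundle with \(w_2=(1,1,1)\) and \(p_1=-1\) over \(\#3\,\mathbb{CP}^2\). The expected dimensions are \(-4\) and \(-10\), so a generic metric has no ASD connection on either bundle \cite{FU,DK}.
\item The bundle of charge one over \(S^4\), for any simple group. For the round metric, an irreducible ASD connection needs charge at least \(n/2\) for \(SU(n)\), and at least \(3\) for \(E_8\) \cite{AHS}.
\item The fibre product of finitely many positive bundles with semisimple groups. Thus one metric serves all of them at once. Taking the bundles equal, we obtain metrics with arbitrarily many inequivalent ASD connections on a given positive bundle.
\end{enumerate}
\end{remark}

To describe the proof, we need two definitions. A conformal structure near that of \(g\) is determined by its bundle of ASD forms, which is the graph of a small homomorphism \(m\colon\Lambda^-\to\Lambda^+\), and every small \(m\) occurs \cite[\S1.1]{DK}. The ASD equation for this structure is \(F^+=mF^-\). Call an instanton \((g,A)\) \emph{regular} if the linearized operator
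\begin{equation}\label{linearized}
(a,m)\longmapsto d_A^+a-mF_A
\end{equation}
maps onto \(\Omega^+(\fg_P)\). Since \(d_A^+\) has closed range of finite codimension, it suffices that the image be dense in \(L^2\).

Next, call \((X',P')\) a \emph{stabilization} of \((X,P)\) if, up to an orientation-preserving isomorphism, \(X'=X\,\#\,n(S^1\times S^3)\) and \(P'\) is the pullback of \(P\) under the collapsing map \(X'\to X\). Stabilization does not change the charges. The following surgery result allows us to stabilize freely; it is proved in \S\ref{loops}--\S\ref{surgery}.

\begin{proposition}\label{p:surgery}
If some stabilization of \((X,P)\) carries a regular instanton with holonomy \(G\), then so does \((X,P)\).
\end{proposition}

It remains to find an instanton on a stabilization. The usual way to cancel \(F^+\) is to glue in concentrated instantons, but each of them adds a unit of charge. We use thin one-handles, which add none. In \S\ref{handles} we show that a handle joining \(p\) to \(q\) uses the ASD curvature at \(q\) to change the mean of the SD curvature near \(p\). Positivity guarantees a supply of ASD curvature. In \S\ref{clouds} we attach many handles at once and reduce \(\|F^+\|_{L^2}\) by a definite amount. The constants do not depend on the manifold, so this step can be repeated. Once \(F^+\) is small, one more application gives an exact solution (\S\ref{exact}). Theorem~\ref{t:main} is deduced in \S\ref{proof-main}.

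\begin{remark}
Several ideas are borrowed. The plan of first lowering the \(L^2\)-norm by many small connected sums, and then solving exactly, comes from Taubes' construction of ASD metrics \cite{T92}. The interaction between the two ends of a neck appears in Donaldson's gluing theory \cite{D86}, and Malchiodi and Malizia \cite{MM} use its analogue to lower the Weyl energy. Proposition~\ref{p:surgery} is modelled on the codimension-three surgery theorem for positive scalar curvature \cite{GL}, and its proof uses function spaces like those of Donaldson and Sullivan \cite{DS}.
\end{remark}

\section{A gluing formula}\label{handles}
Fix a radial cut-off function \(0\le\chi\le1\), with \(\chi(x)=1\) for \(|x|\le1\) and \(\chi(x)=0\) for \(|x|\ge2\). Put \(E^\pm=\Lambda^\pm(\R^4)\otimes\fg\). For a constant form \(K=\frac12\sum K_{ij}\,dx_i\wedge dx_j\) in \(E^+\oplus E^-\), set:
\[
u_K=\tfrac12\sum K_{ij}\,x_i\,dx_j,\qquad du_K=K.
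\]
Let \(S=G\times O^-(4)\), where \(O^-(4)\) consists of the orientation-reversing orthogonal maps. For \(s=(h,T)\in S\) and \(\lambda>0\), the map
\[
\varphi_{s,\lambda}(x)=\sqrt\lambda\,\frac{Tx}{|x|^2}
\]
is conformal and preserves orientation. Its inverse is \(\varphi_{s^{-1},\lambda}\). On \(\fg\)-valued forms, we write \(\varphi_{s,\lambda}^*\) and \(s^*\) for pullback by \(\varphi_{s,\lambda}\) and by \(T\), each followed by \(\operatorname{Ad}_h^{-1}\). Note that \(s^*\) maps \(E^-\) isometrically onto \(E^+\). For a \(1\)-form \(v\) on the closed unit ball, define:
\[
\Sigma_{s,\lambda}v=\bigl(d\chi\wedge\varphi_{s,\lambda}^*v\bigr)^+.
\]
This SD form is supported in \(1\le|x|\le2\).

\begin{lemma}\label{dipole}
Let \(K\in E^+\oplus E^-\), \(s\in S\), and \(0<\lambda\le1\).
\begin{enumerate}
\item[(a)] \(\Sigma_{s,\lambda}u_K=\lambda\,\Sigma_{s,1}u_K\), and \(\int_{\R^4}\Sigma_{s,1}u_K=-\frac{\pi^2}{2}\,s^*K^-\).
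\item[(b)] \(\varphi_{s,\lambda}^*K\) has mean zero on every sphere centered at the origin.
\item[(c)] \(\|\Sigma_{s,\lambda}v\|_{C^{1,1/2}}+\lambda\|\partial_\lambda\Sigma_{s,\lambda}v\|_{C^{1,1/2}}\le C\sqrt\lambda\,\|v\|_{C^{2,1/2}}\).
\end{enumerate}
Here integrals and means are taken componentwise.
\end{lemma}
\begin{proof}
Put \(r=|x|\) and \(K'=s^*K\). Since \(K_{ij}\) is skew, we have:
\[
\varphi_{s,\lambda}^*u_K=\lambda r^{-4}u_{K'}.
\]
The mean of \(x_ix_j\) on the sphere of radius \(r\) is \(r^2\delta_{ij}/4\). Hence the mean of \(dr\wedge u_{K'}\) is \(rK'/4\), and:
\[
\int_{\R^4}d\chi\wedge r^{-4}u_{K'}=2\pi^2\int_0^\infty\chi'(r)\,\frac{K'}4\,dr=-\frac{\pi^2}2K'.
\]
Taking SD parts gives (a). The same mean value, applied to
\[
\varphi_{s,\lambda}^*K=\lambda\bigl(r^{-4}K'-4r^{-5}dr\wedge u_{K'}\bigr),
\]
gives (b). For (c), observe that \(\Sigma_{s,\lambda}v=\Sigma_{s,1}v_\lambda\), where \(v_\lambda\) has coefficients \(\sqrt\lambda\,v_i(\sqrt\lambda\,x)\), and that \(\Sigma_{s,1}\) involves no derivatives.
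\end{proof}

Now suppose that \(X\) has a metric which is Euclidean on disjoint oriented coordinate balls of radius \(3\) about two points \(p\) and \(q\), and that \(P\) is trivialized over these balls. We call the balls \emph{feet}. Given \(s=(h,T)\) and \(0<\lambda<1/4\), delete \(\{|x|\le\sqrt\lambda/3\}\) from both feet. Identify the remaining annulus at \(p\) with the one at \(q\) by \(\varphi=\varphi_{s,\lambda}\), and identify the fibres by \(h\). We call this attaching a \emph{handle} with parameter \(s\) and size \(\lambda\).

Attaching finitely many handles with disjoint feet produces a conformal manifold \(X^\#\) with a bundle \(P^\#\). Since \(X\) and \(G\) are connected, \((X^\#,P^\#)\) is a stabilization of \((X,P)\).

Let \(f\) be a \(\fg_P\)-valued form on \(X\), given by \(f_p\) and \(f_q\) in the feet of a handle. Define a form \(Jf\) on \(X^\#\), equal to \(f\) away from the handles, by the following formula in the chart at \(p\):
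\begin{equation}\label{J}
Jf=(\chi\circ\varphi)\,f_p+\chi\,\varphi^*f_q.
\end{equation}
The formula is symmetric in \(p\) and \(q\). The operator \(J\) has a right inverse \(I\). Namely, let \(If'\) equal \(f'\) away from the feet, \((1-\chi(2x))f'\) in the foot at \(p\), and \((\varphi^{-1})^*(\chi(2x)f')\) in the foot at \(q\).

Applying \eqref{J} to the connection forms \(A_p,A_q\) of a connection \(A\), we obtain a connection \(A^\#\) on \(P^\#\). Let \(\Sigma A\) be the SD form on \(X\) which, for each handle, equals \(\Sigma_{s,\lambda}A_q\) near \(p\) and \(\Sigma_{s^{-1},\lambda}A_p\) near \(q\), and which vanishes elsewhere. Define \(\Sigma a\) for \(a\in\Omega^1(\fg_P)\) in the same way.

\begin{lemma}\label{formula}
We have
\[
F^+_{A^\#}=J\bigl(F_A^++\Sigma A+Q(A)\bigr),
\]
where \(Q(A)\) is supported in the feet, is quadratic in the connection forms there, and involves none of their derivatives.
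\end{lemma}
\begin{proof}
On a handle, write \(A^\#=\chi_1v_1+\chi_2v_2\), where \(\chi_1=\chi\circ\varphi\), \(\chi_2=\chi\), \(v_1=A_p\), and \(v_2=\varphi^*A_q\). Then:
\[
F_{A^\#}=JF_A+\sum_{i}d\chi_i\wedge v_i+\omega,\qquad
\omega=\tfrac12\sum_i(\chi_i^2-\chi_i)[v_i\wedge v_i]+\chi_1\chi_2[v_1\wedge v_2].
\]
Pullback by \(\varphi\) commutes with taking SD parts, and each \(\chi_i\) equals \(1\) on the support of the differential of the other. So the SD part of the middle term is \(J\Sigma A\). Set \(Q(A)=I\omega^+\).
\end{proof}

\section{Clouds of handles}\label{clouds}
Let \(\mathcal B\) be the compact set of positive semidefinite invariant forms on \(\fg\) of trace one. Fix \(\kappa_0,V>0\). Call a quadruple \((X,P,g,A)\) \emph{normalized} if:
\[
|F_A|\le1,\qquad \vol(X,g)\le V,\qquad \kappa_b(P)\ge\kappa_0\quad\text{for all }b\in\mathcal B.
\]
In this section and the next, a \emph{constant} depends only on \(G\), \(\kappa_0\), and \(V\); we write \(C,c\) for positive constants. In contrast, the factor implicit in \(O(\eps)\) may also depend on the quadruple and on the parameters \(\mu,L\) introduced below. The scale \(\eps\) is always chosen last.

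We begin by locating the supply of ASD curvature.

\begin{lemma}\label{supply}
There are a finite set \(S_0\subset S\) and a constant \(l\) with the following property. For every normalized quadruple there are open sets \(U_1,\dots,U_l\subset X\), each of volume at least \(\kappa_0/2\), such that
\begin{equation}\label{span}
\sum_{j=1}^l\sum_{s\in S_0}\langle\psi,s^*K_j\rangle^2\ge c\,|\psi|^2\quad\text{for all }\psi\in E^+,
\end{equation}
whenever each \(K_j\in E^-\) represents the value of \(F_A^-\) at a point of \(U_j\), in any oriented orthonormal frame and any trivialization.
\end{lemma}
\begin{proof}
Choose a \((\kappa_0/4V)\)-net \(b_1,\dots,b_l\) in \(\mathcal B\) for the operator norm, and set:
\[
U_j=\bigl\{|F_A^-|^2_{b_j}>\kappa_0/2V\bigr\}.
\]
Since \(|F_A^-|^2_{b_j}\le1\), formula \eqref{charge} gives \(\kappa_0\le\vol(U_j)+\kappa_0/2\). By the choice of the net, \(\sum_j|K_j|_b^2\ge\kappa_0/4V\) for every \(b\in\mathcal B\).

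Let \(|\psi|=1\), and let \(ds\) be the invariant probability measure on \(S\). The quadratic form \(K\mapsto\int_S\langle\psi,s^*K\rangle^2ds\) on \(E^-\) is positive semidefinite, has trace one, and is invariant under \(G\times SO(4)\). By Schur's lemma for \(\Lambda^-\), it equals \(\frac13|K|_b^2\) for some \(b\in\mathcal B\). Finally, choose \(S_0\) so that the maps \(s^*\), \(s\in S_0\), span the same subspace of \(\operatorname{Hom}(E^-,E^+)\) as all the \(s^*\). Then the integral is at most \(C\sum_{s\in S_0}\langle\psi,s^*K\rangle^2\), and \eqref{span} follows.
\end{proof}

Fix a normalized quadruple. From now on, measure distances with \(g_\eps=\eps^{-2}g\), and put \(F=\eps^{-2}F_A\), so that \(|F|_{g_\eps}=|F_A|_g\).

Choose a constant \(R\) so that the Euclidean ball of radius \(R-1\) contains \(16\,l\,|S_0|\) disjoint closed balls of radius \(3\) which miss its center. Take a maximal \(2R\)-separated set \(Z\subset X\), and a maximal \(L_0\)-separated subset of \(Z\), where \(L_0\ge2R\). Call the points of this subset \emph{receivers}. Every point of \(X\) lies within \(2L_0\) of a receiver.

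For small \(\eps\), there are at most \(CL_0^{-4}\eps^{-4}\) receivers, while each \(U_j\) contains at least \(c\,\eps^{-4}\) points of \(Z\); here \(C,c\) do not depend on \(L_0\). So, if \(L_0\) is a large enough constant, we can assign to each receiver \(z\) points \(z_j\in Z\cap U_j\), \(j=1,\dots,l\), in such a way that all the receivers and assigned points are distinct. Call the assigned points \emph{donors}, and call receivers and donors \emph{sites}. The balls of radius \(R\) about the sites are disjoint.

At each site \(z\), choose oriented normal coordinates and a radial gauge for \(A\). Let \(K(z)\in E^+\oplus E^-\) be the value of \(F\) at \(z\). Using a fixed cut-off in the ball of radius \(R\), replace \(g_\eps\) by the Euclidean metric on the ball of radius \(R-1\). Denote the new metric on \(X\) by \(\hat g\), and take all SD parts with respect to it. On a ball of any fixed radius about \(z\), and with any fixed number of derivatives:
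\begin{equation}\label{nearflat}
\hat g=g_{\mathrm{euc}}+O(\eps),\qquad A=O(\eps),\qquad F=K(z)+O(\eps).
\end{equation}
In such a chart we identify SD forms with \(E^+\)-valued functions by projection. We write \(\int_zf\in E^+\) for the integral of a form \(f\) over the ball of radius \(R\) about \(z\).

Next we attach the handles. Let \(T_0^\pm=1,T_1^\pm,T_2^\pm,T_3^\pm\in SO(4)\) be the left and right multiplications by the quaternions \(1,i,j,k\), labelled so that:
\[
T^\pm_\alpha\text{ acts trivially on }\Lambda^\mp,\qquad \sum_\alpha(T_\alpha^\pm)^*=0\text{ on }\Lambda^\pm.
\]
For each index \(k=(z,j,s,\alpha,\beta)\), where \(z\) is a receiver and \(s\in S_0\), attach a handle with parameter \(s_k=s\,T_\alpha^+T_\beta^-\). Its first foot is one of the balls of radius \(3\) near \(z\), and its second foot is one of those near \(z_j\). On each foot, use the translated coordinates of the site and the radial gauge which agrees with the gauge of the site at the center of the foot. On a foot near a site \(z\), these two gauges differ by \(O(\eps)\), and the connection form is:
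\begin{equation}\label{foot}
\eps^2\bigl(u_{K(z)}+O(\eps)\bigr).
\end{equation}

The sizes of the handles will be adjusted. A \emph{control} is a family of real numbers \(t=(t_{z,j,s})\), with the maximum norm \(|t|\). For \(0<\mu\le1/10\) and \(|t|\le\mu/2\), give the handle \(k\) the size:
\[
\lambda_k=\mu+t_k,\qquad t_k=\begin{cases}t_{z,j,s},&\alpha=0,\\0,&\alpha\ne0.\end{cases}
\]
Let \(\sigma_k\) be the form equal to \(\Sigma_{s_k,1}u_{K(z_j)}\) in the first foot and to \(\Sigma_{s_k^{-1},1}u_{K(z)}\) in the second. Set:
\[
\sigma^0=\sum_k\sigma_k,\qquad \sigma(t)=\sum_kt_k\sigma_k.
\]
The \(\sigma_k\) have disjoint supports, and their derivatives of each order are bounded by constants.

\begin{lemma}\label{control}
We have \(\int_z\sigma^0=O(\eps)\) at every site. Given \(\psi_z\in E^+\), \(|\psi_z|\le1\), for each receiver \(z\), there is a control \(t\), linear in \((\psi_z)\) and with \(|t|\le C\), such that:
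\[
\int_z\sigma(t)=\psi_z+O(\eps)\ \text{ at receivers},\qquad \int_z\sigma(t)=O(\eps)\ \text{ at donors}.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{dipole}(a), the integrals of \(\sigma_k\) over its two feet are:
\[
-\tfrac{\pi^2}2\,(T_\alpha^+)^*s^*K^-(z_j),\qquad -\tfrac{\pi^2}2\,(s^{-1})^*\bigl((T_\beta^-)^{-1}\bigr)^*K^-(z).
\]
The first sums to zero over \(\alpha\), and the second sums to zero over \(\beta\). Since \(t_k\) does not depend on \(\beta\), this proves the claims about \(\sigma^0\) and about donors. At a receiver we must solve:
\[
-2\pi^2\sum_{j,s}t_{z,j,s}\,s^*K^-(z_j)=\psi_z.
\]
By \eqref{span}, the adjoint of this linear map is bounded below by a constant. Take the solution of least norm.
\end{proof}

For \(a\in\Omega^1(\fg_P)\), Lemma~\ref{formula} and \eqref{foot} give:
\begin{equation}\label{glued}
F^+_{(A+\eps^2a)^\#}=\eps^2J\Phi(a,t),
\end{equation}
where
\begin{equation}\label{Phi}
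\Phi(a,t)=F^++\mu\sigma^0+d_A^+a+\sigma(t)+\Sigma a+\mathcal R(a,t)
\end{equation}
is a form on the original manifold \(X\), and
\[
\mathcal R(a,t)=\tfrac12\eps^2[a\wedge a]^++\Bigl(\eps^{-2}\Sigma A-\sum_k\lambda_k\sigma_k\Bigr)+\eps^{-2}Q(A+\eps^2a).
\]
The operators \(J\), \(\Sigma\), and \(Q\) depend on \(t\) through the sizes.

Write \(\|\cdot\|\) for the \(C^{2,1/2}\)-norm of a \(1\)-form and the \(C^{1,1/2}\)-norm of an SD form, defined using \(\hat g\) and \(A\). For fixed \(\mu\) and bounded \(\|a\|\), the term \(\mathcal R\) and its first derivatives in \((a,t)\) are \(O(\eps)\) in these norms. Indeed, all sizes lie in \([\mu/2,3\mu/2]\), and differentiating in a size costs one derivative of \(a\), which is available. Derivatives in \((a,t)\) are understood pointwise on \(X\); bounds on them give Lipschitz bounds by integration along segments.

Put \(\En(A)=\int|F_A^+|^2\), a conformally invariant quantity.

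\begin{lemma}\label{decrease}
There are constants \(0<c_0<1\) and \(C_0\) such that, for every normalized quadruple and every \(0<\mu\le1/10\), some stabilization carries a metric and a connection \(A'\) with:
\[
\En(A')\le(1-c_0\mu)\,\En(A)+C_0\mu^2.
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{control} with \(\psi_z=-c\mu K^+(z)\), where \(c\) is so small that \(|t|\le\mu/2\). Let \(A'=A^\#\), and put:
\[
\sigma=\mu\sigma^0+\sigma(t),\qquad f=F^++\sigma.
\]
Then \(|\sigma|\le C\mu\). The \(\hat g\)-volume of \(X\) and the number of handles are at most \(C\eps^{-4}\), so \eqref{glued} gives \(\En(A')=\eps^4\|Jf\|_{L^2}^2+O(\eps)\). By conformal invariance:
\[
\|Jf\|_{L^2}^2\le\|f\|_{L^2}^2+2\sum_{\text{handles}}\int(\chi\circ\varphi)\,\chi\,\langle f_p,\varphi^*f_q\rangle.
\]
Up to \(O(\eps)\), each of \(f_p,f_q\) is the sum of a constant form and \(\sigma\). In the last integral, the two constant forms contribute zero, by Lemma~\ref{dipole}(b). The two \(\sigma\)-terms have disjoint supports. The mixed terms contribute at most \(C\mu^2\), because the pullback of a bounded constant form is at most \(C\mu\) on \(1\le|x|\le2\). Hence:
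\[
\En(A')\le\En(A)+2\eps^4\int_X\langle F^+,\sigma\rangle+C\mu^2+O(\eps).
\]
By \eqref{nearflat} and the choice of \(t\), the middle term equals
\[
-2c\mu\,\eps^4\sum_{\text{receivers}}|K^+(z)|^2+O(\eps).
\]
The balls of radius \(2L_0\) about the receivers cover \(X\), so \(\En(A)\le C\eps^4\sum|K^+(z)|^2+O(\eps)\). The lemma follows by taking \(\eps\) small.
\end{proof}

\section{Exact solutions}\label{exact}
We keep the notation of \S\ref{clouds}. The operator \(d_A^+\) has no right inverse bounded uniformly in \(\eps\). It acquires one when the controls are included, because a source of mean zero can be solved for almost locally.

\begin{lemma}\label{local}
For each site \(z\), let \(f_z\) be an SD form supported within \(3L_0\) of \(z\), with \(\|f_z\|\le1\), whose total integral in the chart at \(z\) is \(O(\eps)\). For every \(L\ge10L_0\) there is a \(1\)-form \(a\), linear in \((f_z)\), such that:
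\[
\|a\|\le C(L),\qquad \Bigl\|d_A^+a-\sum_zf_z\Bigr\|\le C/L+O(\eps).
\]
Here \(C(L)\) depends only on \(L\), \(G\), \(\kappa_0\), and \(V\).
\end{lemma}
\begin{proof}
On SD forms on \(\R^4\), we have \(2d^+d^*=\Delta\). Let \(\Gamma=(4\pi^2|x|^2)^{-1}\), and put \(v_z=2d^*(\Gamma*f_z)\). Then \(d^+v_z=f_z\), and \(\|v_z\|\le C\) by Schauder estimates. Expanding \(\Gamma\) and using the hypothesis on the integral, we find:
\[
|\nabla^iv_z|\le C_i|x|^{-4-i}+O(\eps)\quad\text{for }|x|\ge L.
\]
Set \(a=\sum_z\chi(x/L)\,v_z\), where each term is written in its own chart. By \eqref{nearflat}, the error made by one term is at most \(CL^{-5}+O(\eps)\), and it is supported within \(2L\) of \(z\). At most \(CL^4\) of these supports meet any unit ball, which gives both estimates.
\end{proof}

\begin{lemma}\label{inverse}
For small \(\eps\), the operator \((a,t)\mapsto d_A^+a+\sigma(t)\) has a right inverse \(\mathcal P\), such that \((a,t)=\mathcal Pf\) satisfies \(\|a\|+|t|\le C_1\|f\|\) for a constant \(C_1\).
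\end{lemma}
\begin{proof}
Let \(\|f\|\le1\). Using a partition of unity with bounded derivatives, split \(f\) into pieces supported within \(3L_0\) of the receivers. Let \(\psi_z\) be the integral of the piece at \(z\), and let \(t\) be given by Lemma~\ref{control}. Then \(|t|\le C\), and \(f-\sigma(t)\) is a constant multiple of a sum as in Lemma~\ref{local}. If \(L\) is a large constant and \(\eps\) is small, that lemma gives \(a\), linear in \(f\), with \(\|a\|\le C\) and:
\[
\|d_A^+a+\sigma(t)-f\|\le\tfrac12.
\]
A Neumann series corrects this approximate right inverse to an exact one.
\end{proof}

\begin{lemma}\label{solve}
There is a constant \(0<\delta\le1\) with the following property. If a normalized quadruple satisfies \(|F_A^+|\le\delta\) everywhere, then some stabilization carries a regular instanton with holonomy \(G\).
\end{lemma}
\begin{proof}
By Lemmas~\ref{control} and~\ref{local}, with \(L\) a large enough constant, there is \(a^0\) such that:
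\[
\|a^0\|\le C,\qquad \|d_A^+a^0+\sigma^0\|\le\frac1{10C_1}.
\]
We look for a zero of \(\Phi\) of the form:
\[
(a,t)=(\mu a^0,0)+\mathcal Pf,\qquad \|f\|\le\frac\mu{2C_1}.
\]
For these \(f\) we have \(|t|\le\mu/2\) and \(\|a\|\le C\mu\). By \eqref{Phi}, \(\Phi(a,t)=f+\mathcal N(f)\), where:
\[
\mathcal N(f)=F^++\mu(d_A^+a^0+\sigma^0)+\Sigma a+\mathcal R(a,t).
\]
By Lemma~\ref{dipole}(c), the derivative of \(\Sigma a\) in \(a\) has norm at most \(C\mu^{1/2}\), and its derivative in \(t\) has norm at most \(C\mu^{-1/2}\|a\|\le C\mu^{1/2}\). Using \eqref{nearflat} to bound \(\|F^+\|\), we obtain:
\[
\|\mathcal N(f)\|\le C\delta+\frac\mu{10C_1}+C\mu^{3/2}+O(\eps),\qquad \|D\mathcal N(f)\|\le C\mu^{1/2}+O(\eps).
\]
Choose a small constant \(\mu\), then a small constant \(\delta\), and finally \(\eps\). Then \(-\mathcal N\) is a contraction of the ball, and its fixed point gives a zero of \(\Phi\). By \eqref{glued}, the connection \(A'=(A+\eps^2a)^\#\) is ASD for the smooth conformal structure on \(X^\#\). It is of class \(C^{2,1/2}\), hence smooth after a gauge transformation \cite[\S4.4]{DK}.

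To prove regularity, note that \(D\Phi\) is onto at the solution, since \(1+D\mathcal N\) is invertible. As \(t\) varies, the manifolds \(X^\#\), with their conformal structures and bundles, form a smooth family. Trivialize the family of manifolds and bundles, and differentiate \eqref{glued} at the zero of \(\Phi\). This shows that the image of \eqref{linearized} contains the image of \(J\circ D\Phi\). Since \(J\) has a right inverse, the instanton is regular.

It remains to find the holonomy. Fix a receiver \(z\). The curvature of \(A'\) at its donor \(z_j\) is \(\eps^2K_j'\), where \(|K_j'-K^-(z_j)|\le C\mu+O(\eps)\). Parallel transport from \(z\) to \(z_j\) through the handle with parameter \(s=(h,T)\in S_0\) is \(h+O(\eps)\). The holonomy algebra at \(z\) contains all values of the curvature transported to \(z\). Suppose that a unit vector \(\xi\in\fg\) is orthogonal to it, and let \(\psi=\omega\otimes\xi\) with \(\omega\in\Lambda^+\) of unit length. Then:
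\[
|\langle\psi,s^*K^-(z_j)\rangle|\le C\mu+O(\eps)\quad\text{for all }j\text{ and all }s\in S_0.
\]
This contradicts \eqref{span}, provided \(\mu\) was chosen small enough. So the holonomy algebra is \(\fg\), and the holonomy group is \(G\).
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{proof-main}
Let \((g,A)\) be an instanton, and let \(b\in\mathcal B\). By \eqref{charge}, \(\kappa_b(P)\ge0\). If equality holds, then \(F_A\) takes values in the proper ideal \(\ker b\). By the Ambrose--Singer theorem, the holonomy algebra lies in this ideal, so the holonomy group is not \(G\). Thus positivity is necessary.

Conversely, let \(P\) be positive, and choose any metric and any connection \(A_0\). Let \(\kappa\) be the charge of \(P\) for the fixed inner product on \(\fg\). Set:
\[
\kappa_0=\min_{b\in\mathcal B}\kappa_b(P)>0,\qquad \En_0=\max\{\En(A_0),1\},\qquad V=\kappa+2\En_0+1.
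\]
These numbers determine the constants \(c_0,C_0,\delta\) of Lemmas~\ref{decrease} and~\ref{solve}.

Consider any metric \(g\) and connection \(A\) on a stabilization, with \(\En(A)\le\En_0\). Replacing \(g\) by \(w^{1/2}g\) multiplies the volume form by \(w\) and divides \(|F_A^\pm|^2\) by \(w\). Since \(\int|F_A|^2=\kappa+2\En(A)\), the choice
\[
w=|F_A|^2+\vol(g)^{-1}
\]
makes the quadruple normalized. Hence Lemma~\ref{decrease} applies.

Fix \(\mu\le1/10\) so that \(\En_*=C_0\mu/c_0\) is smaller than \(\delta^2\). The conclusion of that lemma reads:
\[
\En(A')-\En_*\le(1-c_0\mu)\bigl(\En(A)-\En_*\bigr).
\]
In particular \(\En(A')\le\En_0\), so the step can be repeated with the same constants. After finitely many steps, we have a metric \(g\) and a connection \(A\) on a stabilization with \(\En(A)\le\delta^2\). Now rescale using:
\[
w=|F_A^-|^2+\delta^{-2}|F_A^+|^2+\vol(g)^{-1}.
\]
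The new volume is at most \(\kappa+3\le V\). The quadruple is therefore normalized, and \(|F_A^+|\le\delta\) everywhere. Lemma~\ref{solve} gives a regular instanton with holonomy \(G\) on a further stabilization, and Proposition~\ref{p:surgery} gives one on \(P\). \qed

\section{Loops with trivial holonomy}\label{loops}
We turn to Proposition~\ref{p:surgery}. By induction, it suffices to remove one summand. So let \((Y,P')\) be a stabilization of \((X,P)\) with \(Y=X\,\#\,(S^1\times S^3)\), and let \((g,A)\) be a regular instanton on \(P'\) with holonomy \(G\). From now on, constants may depend on these data.

We will perform surgery on a loop \(\gamma\). The connection can be extended flatly over the new disc only if its holonomy along \(\gamma\) is trivial. In that case we trivialize \(P'|_\gamma\) by parallel transport, so that \(\int_\gamma a\in\fg\) is defined for \(a\in\Omega^1(\fg_{P'})\).

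\begin{lemma}\label{loop}
Every free homotopy class in \(Y\) contains an embedded loop \(\gamma\) with trivial holonomy such that the map \(v\mapsto\int_\gamma\iota_vF_A\), from vector fields to \(\fg\), is onto.
\end{lemma}
\begin{proof}
By the Ambrose--Singer theorem, finitely many values \(F_A(v_i,w_i)\), transported to a base point along suitable paths, span \(\fg\). Run out and back along each of these paths, passing through its endpoint in the direction \(w_i\). Perturb the resulting path to an embedded arc \(\alpha\). Spanning is an open condition, so the values \(F_A(\,\cdot\,,\dot\alpha)\), transported along \(\alpha\), span \(\fg\).

Up to sign, the derivative of parallel transport along \(\alpha\) under a variation \(v\) is \(\int_\alpha\iota_vF_A\). Hence there is a family of embedded arcs \(\alpha_\xi\), for small \(\xi\in\fg\), with \(\alpha_0=\alpha\), whose parallel transport is a local diffeomorphism from \(\fg\) to \(G\). We may assume that they differ from \(\alpha\) only along a compact subarc \(\alpha'\) of its interior.

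Close up \(\alpha\) by a path in \(Y-\alpha'\) to a loop in the given class. The finitely many paths used above can be perturbed off \(\alpha'\), so the restricted holonomy group of \(A\) on \(Y-\alpha'\) is still \(G\). Thus we can make the holonomy trivial by inserting a null-homotopic loop in \(Y-\alpha'\) into the closing path. Now perturb the closing path so that the whole loop is smooth and embedded. This changes the holonomy by an arbitrarily small amount, which we correct by replacing \(\alpha\) with some \(\alpha_\xi\). The loop remains embedded, because the closing path stays at a definite distance from \(\alpha'\). The surjectivity persists for small \(\xi\).
\end{proof}

Apply the lemma to the class of the circle \(S^1\times\mathrm{pt}\) in the summand \(S^1\times S^3\). Homotopic embedded loops in a \(4\)-manifold are isotopic. After pulling back \((g,A)\) by an ambient isotopy, we may therefore assume that \(\gamma\) is this circle. Put:
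\[
N_\rho=\{(\theta,x)\in\R/\Z\times\R^3:\ |x|<\rho\},
\]
and identify \(N_2\) with a product neighbourhood of \(\gamma\). Extend the trivialization of \(P'|_\gamma\) by radial parallel transport. Then \(|A|\le C|x|\) on \(N_1\).

The next lemma solves the linearized equation with a prescribed change of holonomy.

\begin{lemma}\label{outer}
There is a finite-dimensional space \(\mathcal M\) of smooth homomorphisms \(\Lambda^-\to\Lambda^+\), vanishing near \(\gamma\), with the following property. Let \(0<\rho<1\), let \(e\) be a \(\fg_{P'}\)-valued SD form of class \(L^2\) vanishing on \(N_\rho\), and let \(\tau\in\fg\). Then there are \(a\) and \(m\in\mathcal M\), linear in \((e,\tau)\), such that \(d_A^+a-mF_A=e\) and:
\begin{gather*}
\|a\|_{W^{1,q}}+|m|\le C_\rho\bigl(\|e\|_{L^q}+|\tau|\bigr),\quad q=2,3,\\
|x|^{-1}|a-\tau\,d\theta|+|\nabla a|\le C_\rho\bigl(\|e\|_{L^2}+|\tau|\bigr)\quad\text{on }N_{\rho/2}.
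\end{gather*}
\end{lemma}
\begin{proof}
Let \(\Pi\) be the orthogonal projection onto the finite-dimensional space \(H=\ker(d_A^+)^*\). Hodge theory gives a pseudodifferential operator \(\mathcal G\) of order \(-1\) with \(d_A^+\mathcal G=1-\Pi\). For smooth \(m\) and smooth \(a_0\in\ker d_A^+\), set:
\[
\mathcal T(m,a_0)=\Bigl(\Pi(mF_A),\ \int_\gamma\bigl(\mathcal G(mF_A)+a_0\bigr)\Bigr)\in H\oplus\fg.
\]
We claim that \(\mathcal T\) is onto. Its first component is onto by regularity. Pulling back the instanton by the horizontal lift of the flow of a vector field \(v\) gives a solution \((\iota_vF_A,m_v)\) of the linearized equation. Thus the image of \(\mathcal T\) contains \((0,\int_\gamma\iota_vF_A)\), and the claim follows from Lemma~\ref{loop}.

Since \(W^{1,5}\subset C^0\), the map \(\mathcal T\) is continuous in \(m\) for the \(L^5\)-norm. The homomorphisms vanishing near \(\gamma\) are dense in \(L^5\). Hence \(\mathcal T\) is already onto on a finite-dimensional space of pairs \((m,a_0)\) with \(m\) vanishing near \(\gamma\). Let \(\mathcal M\) consist of these \(m\).

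The form \(\mathcal Ge\) is smooth on \(N_\rho\), and each of its derivatives on \(N_{\rho/2}\) is bounded by \(C_\rho\|e\|_{L^2}\). Choose \((m,a_0)\) linearly, so that:
\[
\mathcal T(m,a_0)=\Bigl(-\Pi e,\ \tau-\int_\gamma\mathcal Ge\Bigr).
\]
Then \(a'=\mathcal G(e+mF_A)+a_0\) solves the equation, and \(\int_\gamma a'=\tau\). Consequently,
\[
\xi(\theta,x)=\chi(2x)\Bigl(\tau\theta-\int_0^\theta a'_\theta(\vartheta,0)\,d\vartheta-\sum_ix_i\,a'_i(\theta,0)\Bigr)
\]
is periodic in \(\theta\); here \(a'_\theta,a'_i\) are the components of \(a'\). The form \(a=a'+d_A\xi\) solves the same equation, since \(F_A^+=0\). It equals \(\tau\,d\theta\) at every point of \(\gamma\), and the estimates follow.
\end{proof}

\section{The surgery neck}\label{neck}
Let \(M=S^1\times S^3\), with \(\theta\) the coordinate on the first factor. Regard \(N_2\) also as a neighbourhood of \(S^1\times\mathrm{pt}\) in \(M\), and as a neighbourhood of a great circle in \(S^4\). Fix a metric on \(M\) which agrees with \(g\) on \(N_1\), and any metric on \(S^4\). For small \(r>0\), define:
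\[
Y_r=(Y-N_r)\cup(S^4-N_r),\qquad M_r=(M-N_r)\cup(S^4-N_r).
\]
The pieces are glued along \(|x|=r\), and their collars are matched by \((\theta,x)\mapsto(\theta,r^2x/|x|^2)\). We call them the \emph{outer} and \emph{inner} sides, and orient the inner side compatibly with the outer. As \(S^4-N_r\cong D^2\times S^2\), this is surgery along the circle. Thus:
\[
Y_r\cong X,\qquad M_r\cong S^4.
\]
Give \(Y_r\) and \(M_r\) smooth metrics which equal the given ones outside the two shells \(r\le|x|\le2r\), and which are equivalent to them on these shells, uniformly in \(r\). Use the same interpolation for \(Y_r\) and \(M_r\).

On \(M_r\), the equation \(d^+a=e\) is always solvable. We need to know how the solution behaves as \(r\to0\).

\begin{lemma}\label{inner}
For each real SD form \(e\in L^2(M_r)\) there are a \(1\)-form \(a\) and a number \(\tau\), linear in \(e\), such that \(d^+a=e\) and:
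\begin{gather}
\|da\|_{L^2(M_r)}+\|a-\tau\,d\theta\|_{L^4(M-N_r)}\le C\|e\|_{L^2},\label{good}\\
\|a\|_{L^4(M_r)}+|\tau|\le Cr^{-1/2}\|e\|_{L^2},\label{bad}
\end{gather}
with \(C\) independent of \(r\). Moreover, \(\|a\|_{L^6}+\|da\|_{L^3}\le C(r)\|e\|_{L^3}\).
\end{lemma}
\begin{proof}
Assume \(\|e\|_{L^2}=1\). Since \(H^2(M_r;\R)=0\), Hodge theory gives a unique exact form \(\omega\) with \(\omega^+=e\). From \(\int\omega\wedge\omega=0\) we get \(\|\omega\|_{L^2}=\sqrt2\). We must choose a primitive of \(\omega\).

\emph{Step 1: a primitive on the neck.} Let \(W\) be the union of the two shells \(r\le|x|\le4r\). Cover \(\R/\Z\) by intervals of length comparable to \(r\), with consecutive overlaps of comparable length and no triple overlaps. Let \(W_j\) be the corresponding pieces of \(W\). After rescaling by \(1/r\), each \(W_j\) is uniformly equivalent to a fixed Lipschitz domain, the product of an interval and a spherical shell in \(\R^3\).

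On such a domain, a bounded linear operator assigns to each exact \(L^q\)-form a primitive in \(W^{1,q}\), for \(1<q<\infty\); see \cite{CM}. By the embedding \(W^{1,2}\subset L^4\) and scale invariance, we get primitives \(\beta_j\) of \(\omega|_{W_j}\) with:
\[
\|\beta_j\|_{L^4}\le C\|\omega\|_{L^2(W_j)}.
\]
The overlaps are simply connected. So \(\beta_j-\beta_{j+1}=df_j\) there, where \(f_j\) has mean zero and \(\|f_j\|_{L^4}\le Cr\|df_j\|_{L^4}\). On the overlap use \(\beta_j-d(\eta_jf_j)\), where \(\eta_j(\theta)\) rises from \(0\) to \(1\) and \(|d\eta_j|\le C/r\). This gives a primitive \(\beta\) on all of \(W\). Summing over \(j\), and using H\"older's inequality on each piece, we find:
\[
\|\beta\|_{L^4(W)}+r^{-1}\|\beta\|_{L^2(W)}\le C.
\]

\emph{Step 2: primitives on the two sides.} Let \(\eta=\chi(x/2r)\) on each side. The closed form \(\omega-d(\eta\beta)\) has bounded \(L^2\)-norm and vanishes on the two shells \(r\le|x|\le2r\). Its restrictions to the two sides therefore extend by zero to closed forms on \(M\) and on \(S^4\). Neither manifold has second cohomology, so these forms have primitives \(a_1\) and \(a_2\) with \(\|a_i\|_{W^{1,2}}\le C\).

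Hardy's inequality in the \(x\)-variables gives \(\|a_i\|_{L^2(N_{2r})}\le Cr\). Both \(a_i\) are closed on \(N_{2r}\), so there:
\begin{equation}\label{match}
a_1+\tau\,d\theta=a_2+df.
\end{equation}
Here \(f\) is a function of mean zero, and \(\tau\) is the mean of \((a_2-a_1)(\partial_\theta)\). The volume of \(N_{2r}\) is comparable to \(r^3\). Hence:
\begin{equation}\label{tube}
|\tau|\le Cr^{-1/2},\qquad \|df\|_{L^2(N_{2r})}\le Cr,\qquad \|df\|_{L^4(N_{2r})}\le C.
\end{equation}

\emph{Step 3: extending \(f\) over \(S^4\).} Let \(\bar f(\theta)\) be the mean of \(f(\theta,\cdot)\) over \(|x|<r\). By \eqref{tube}, \(\|\bar f'\|_{L^2(\R/\Z)}\le Cr^{-1/2}\). Together with the Poincar\'e inequality on \(N_{2r}\), this also gives \(|\bar f|\le Cr^{-1/2}\). Define on \(N_1\):
\[
\hat f(\theta,x)=\frac12\int_{-1}^1\bar f(\theta+u|x|)\,du.
\]
Then \(|d\hat f|\) is at most \(C\) times the mean of \(|\bar f'|\) over \([\theta-|x|,\theta+|x|]\). Young's inequality gives:
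\[
\int_0^1|d\hat f(\theta,x)|^4\,d\theta\le C|x|^{-1}\|\bar f'\|_{L^2}^4.
\]
Since \(|x|^{-1}\) is locally integrable on \(\R^3\), we obtain \(\|d\hat f\|_{L^4(N_1)}\le Cr^{-1/2}\).

For \(r\le|x|\le2r\), the value \(\hat f(\theta,x)\) is the mean of \(f\) over a subset filling a definite fraction of the cylinder \([\theta-2r,\theta+2r]\times\{|x|<2r\}\). The Poincar\'e inequality on cylinders of this size yields:
\[
\|f-\hat f\|_{L^4(N_{2r}-N_r)}\le Cr\|df\|_{L^4(N_{2r})}\le Cr.
\]
Let \(\zeta\) be a cut-off supported in \(N_{2r}\) and equal to \(1\) on \(N_{3r/2}\), with \(|d\zeta|\le C/r\). Then
\[
\tilde f=\zeta f+(1-\zeta)\,\chi(2x)\,\hat f
\]
is a function on \(S^4\) which equals \(f\) on \(N_{3r/2}\), and \(\|d\tilde f\|_{L^4}\le Cr^{-1/2}\).

\emph{Step 4: conclusion.} Set:
\[
a=\begin{cases}\eta\beta+a_1+\tau\,d\theta&\text{on the outer side},\\ \eta\beta+a_2+d\tilde f&\text{on the inner side}.\end{cases}
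\]
Near \(|x|=r\), the form \(a-\eta\beta\) is the pullback of the closed form \eqref{match} under the Lipschitz map folding both sides onto \(N_{2r}-N_r\). So it is closed there as a distribution, and \(da=\omega\) on all of \(M_r\). The bounds \eqref{good} and \eqref{bad} follow from Steps 1--3.

Every choice above can be made linearly. For fixed \(r\), the map \(e\mapsto\omega\) is bounded on \(L^3\). Since \(W^{1,3}\subset L^6\), the remaining steps are also bounded with the exponents \((3,6)\) in place of \((2,4)\). This gives the last assertion.
\end{proof}

\section{Proof of Proposition \ref{p:surgery}}\label{surgery}
Use the trivialization of \(P'\) on \(N_1\) to extend it trivially over the inner side of \(Y_r\). Denote this bundle by \(P_r\). Let \(A_r\) be the connection which is trivial on the inner side, equals \((1-\chi(x/2r))A\) on \(N_1-N_r\subset Y\), and equals \(A\) elsewhere. Since \(|A|\le C|x|\), its curvature is bounded. It is ASD outside \(N_{4r}-N_{2r}\), so:
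\begin{equation}\label{error}
\|F_{A_r}^+\|_{L^p}\le Cr^{3/p},\qquad 2\le p\le3.
\end{equation}

First we identify \(P_r\). The same cut-off formula defines a connection on \(P'\) with the same Chern--Weil integrals. Thus \(P_r\), \(P'\), and \(P\) have the same charges. Under \(Y_r\cong X\), the bundles \(P_r\) and \(P\) are isomorphic outside a ball, so one is obtained from the other by regluing with an element of \(\pi_3(G)\). This group is free abelian, with one generator for each simple factor of \(\fg\), and its elements are detected by the charges. Hence \(P_r\cong P\).

Fix \(\rho>0\) so small that \(2\rho<1\) and the elements of \(\mathcal M\) vanish on \(N_{2\rho}\); we will impose one more smallness condition below. For \(r\ll\rho\), these elements are defined on \(Y_r\). Set:
\[
\mathcal D(a,m)=d_{A_r}^+a-mF_{A_r}^-,\qquad \|(a,m)\|_p=\|a\|_{L^{2p}}+\|d_{A_r}a\|_{L^p}+|m|.
\]

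\begin{lemma}\label{parametrix}
For each small \(r\) there is an exponent \(p\in(2,2.1)\) and a right inverse \(\mathcal P_r\) of \(\mathcal D\) such that
\[
\|\mathcal P_re\|_p\le Cr^{-1/2}\|e\|_{L^p},
\]
with \(C\) independent of \(r\).
\end{lemma}
\begin{proof}
Let \(\|e\|_{L^2}=1\). Write \(e=e_{\mathrm{in}}+e_{\mathrm{out}}\), where \(e_{\mathrm{out}}\) is the restriction of \(e\) to \(Y-N_\rho\). Regard \(e_{\mathrm{in}}\) as a \(\fg\)-valued form on \(M_r\). Lemma~\ref{inner}, applied to each component, gives \(a_{\mathrm{in}}\) and \(\tau\in\fg\). On the outer side, put:
\[
a^\circ=a_{\mathrm{in}}-\tau\,d\theta,\qquad \chi_\rho=\chi(x/\rho),\qquad e'=e_{\mathrm{out}}-(d\chi_\rho\wedge a^\circ)^+.
\]
The form \(e'\) lives on \(Y\) and vanishes on \(N_\rho\). By \eqref{good}, \(\|e'\|_{L^2}\le C_\rho\). Let \((a_{\mathrm{out}},m)\) be the solution given by Lemma~\ref{outer} for \((e',\tau)\). Define \(a=a_{\mathrm{in}}\) on the inner side, and on the outer side:
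\[
a=\chi_\rho a^\circ+\tilde a,\qquad \tilde a=a_{\mathrm{out}}-\chi(x/2r)\,(a_{\mathrm{out}}-\tau\,d\theta).
\]
This equals \(a_{\mathrm{in}}\) for \(|x|\le2r\), so the two definitions fit together. The estimates of the two lemmas give:
\[
\|(a,m)\|_2\le C_\rho r^{-1/2},\qquad |d_{A_r}\tilde a|\le C_\rho r^{-1/2}\quad\text{on }N_{4r}-N_r.
\]
The error \(\mathcal D(a,m)-e\) vanishes on the inner side. On the outer side, it is the sum of \(\chi_\rho[A_r\wedge a^\circ]^+\) and the restriction of \(d_{A_r}^+\tilde a\) to \(N_{4r}-N_r\). Using \eqref{good} for the first term, we get:
\[
\|\mathcal D(a,m)-e\|_{L^2}\le C\|A\|_{L^4(N_{2\rho})}+C_\rho\,r^{-1/2}\,r^{3/2},
\]
where \(C\) does not depend on \(\rho\) or \(r\). Choose \(\rho\), and then \(r\), so that this is at most \(1/4\).

For fixed \(r\), the linear map \(e\mapsto(a,m)\) is also bounded from \(L^3\) to the norm \(\|\cdot\|_3\). Apply the Riesz--Thorin theorem to the maps sending \(e\) to \(a\), to \(d_{A_r}a\), to \(m\), and to the error. For \(p>2\) close enough to \(2\), depending on \(r\), their norms at most double when \(2\) is replaced by \(p\). The error operator then has norm at most \(1/2\) on \(L^p\), and a Neumann series gives \(\mathcal P_r\).
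\end{proof}

We now solve the equation \(F^+_{A_r+a}=mF^-_{A_r+a}\). With \((a,m)=\mathcal P_re\), it becomes:
\[
e=-F_{A_r}^+-\tfrac12[a\wedge a]^++m\bigl(d_{A_r}^-a+\tfrac12[a\wedge a]^-\bigr).
\]
On the ball \(\|e\|_{L^p}\le r^{4/3}\) we have \(\|(a,m)\|_p\le Cr^{5/6}\). By H\"older's inequality, the right-hand side is Lipschitz in \(e\) with constant \(Cr^{5/6}\,r^{-1/2}=Cr^{1/3}\). By \eqref{error}, its value at \(e=0\) is \(o(r^{4/3})\), since \(3/p>1.4\). For small \(r\), the contraction principle gives a solution. The corresponding conformal structure is smooth, because \(m\in\mathcal M\).

The connection \(A_r+a\) is of class \(L^{2p}\) with \(2p>4\). On a small ball, rescaled to unit size, its connection form is small in \(L^{2p}\). The implicit function theorem then gives a gauge transformation in \(W^{1,2p}\subset C^0\) which makes this form coclosed. In that gauge the ASD equation is elliptic and subcritical, so the connection is smooth. The transition functions between such gauges are then smooth as well. We obtain a smooth instanton on a bundle isomorphic to \(P_r\cong P\).

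This instanton is regular. Indeed, the linearization of the equation at the solution, composed with \(\mathcal P_r\), differs from the identity of \(L^p\) by at most \(Cr^{1/3}\), and so it is onto.

Finally, let \(r\to0\). On compact subsets of \(Y-\gamma\), the conformal structures converge smoothly to that of \(g\), the connections converge to \(A\) in \(L^4\), and their curvatures converge in \(L^2\). In particular, no curvature concentrates there. By Uhlenbeck's compactness theorem \cite{U}, \cite[\S4.4]{DK}, a subsequence converges smoothly to \(A\) on these sets, after gauge transformations. Finitely many values of \(F_A\), transported along paths in \(Y-\gamma\), span \(\fg\). This condition is open, so it also holds for our solution for some small \(r\). That solution has holonomy \(G\), which proves Proposition~\ref{p:surgery}. \qed

\end{document}
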